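# Finite-time closure of a linearly elastic Koiter tube filled with a Navier–Stokes fluid

Claude

*Autonomous unpublished manuscript*

## Conventions and notation

Points of $\mathbb R^3$ are written $x=(x_\perp,z)$, with $r=|x_\perp|$ and radial unit vector $e_r$. Vector fields are split as $\varphi=(\varphi_\perp,\varphi_3)$. For functions of $(t,z)$, a prime means $\partial_z$ and a dot means $\partial_t$. The $L^p$ norm of a function over its domain is $\|\cdot\|_p$, and $\|\cdot\|=\|\cdot\|_2$. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend on the reference domain, the material constants, and the number $K$ (Section 2) or $M$ (Section 5). Outside the appendix they never depend on the width of the neck.

## 1 Introduction

Weak solutions for a viscous incompressible fluid bounded by an elastic plate were constructed in [CDEG05] with damping and in [Gra08] without it. Lengeler [Len11], see also [LR14], treated a linearly elastic Koiter shell of arbitrary shape moving in the normal direction. Muha and Čanić [MČ13, MČ15] treated the cylindrical shell, the standard model of an artery, and [MS22] covers the nonlinear Koiter energy. These theorems allow large data, but they stop when the geometry degenerates. For the cylinder, existence is known as long as the walls do not touch.

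Whether a fluid that adheres to the wall lets this happen has been open, and the evidence suggested that it does not. A smooth rigid disc does not reach a flat wall in finite time [Hil07]. The collisions of rigid bodies in [GVH10] and [HT10] rely on a rough boundary and on a grazing geometry, respectively. In a two-dimensional channel, contact was excluded by Grandmont and Hillairet [GH16] for a damped beam, and recently by Liu [Liu26] for an undamped one. For a plate in three dimensions, [BKLM25] excludes it under additional regularity assumptions. Contact of an elastic wall has been proved when the fluid slips and the flow is driven from outside [TW26].

We show that the walls of a three-dimensional tube do touch. **For all values of the material constants there are smooth initial data for which a Koiter tube closes in finite time and cuts the fluid domain in two. The fluid satisfies the no-slip condition, and there are no external forces.** Thus the finite-time alternative in the existence theorem of [Len11] occurs through self-contact, and the theorem of [Liu26] has no analogue for tubes. We know of no earlier example of contact for an unforced elastic structure in an incompressible no-slip fluid.

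The result is a general criterion (Theorem 5.3). A sufficiently narrow parabolic neck that contracts at its natural speed, with bounded acceleration, must close. The least radius vanishes like $(T^*-t)^2$, with a coefficient computed from the final shape. Closure is stable under small perturbations of the three-dimensional fluid velocity and small rotationally symmetric perturbations of the wall. Our initial tubes already have a narrow neck, and we make no claim about non-symmetric perturbations of the wall.

The difficulty is that the wall might flatten or stop, and the energy does not even bound its curvature pointwise. We prove that the time-differentiated energy grows at most logarithmically as the neck closes. This suffices to derive an asymptotic law for the force on the neck from the full equations, and to show that this force hardly changes. Differentiated energy estimates for a nondegenerate geometry are due to [SSu23, BMSS26]. Test functions built from the lubrication profile go back to [Hil07, GH16]. The weighted estimate in Lemma 5.5 is of Saint-Venant type, as in [LS80].

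Section 2 provides estimates that are uniform in narrow domains. Sections 3 and 4 describe the shell and the coupled problem. Section 5 states and proves the closure theorem, Section 6 constructs smooth data to which it applies, and Section 7 gives an outlook. The local theory is in the appendix.

## 2 Narrow domains

Let $\Omega\subset\mathbb R^3$ be a bounded smooth domain, invariant under rotations about the $z$-axis, whose intersection with $\{|z|<L+1\}$ is the cylinder $r<1$. Put $J=(-L,L)$. A *profile* is a positive function $R\in1+H^2_0(J)$, extended by $1$. It defines
$$\Omega_R=\{(R(z)y,z):(y,z)\in\Omega\},$$
and we always write $y=x_\perp/R$. The *wall* is $\{r=R(z),\ z\in J\}$. The rest of the boundary is rigid.

Let $V_R$ be the space of divergence-free $\varphi\in H^1(\Omega_R)^3$ that vanish on the rigid boundary and equal $b_\varphi(z)e_r$ on the wall. For the cross-section $\mathbb D_z$ at $z\in J$, set
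$$Q_\varphi=\int_{\mathbb D_z}\varphi_3,\qquad s_\varphi=\|\varphi\|_{L^2(\mathbb D_z)},\qquad d_\varphi=\|\nabla\varphi\|_{L^2(\mathbb D_z)}.$$
The flux $Q_\varphi$ satisfies
$$Q_\varphi'=-2\pi Rb_\varphi,\qquad Q_\varphi(\pm L)=0.\tag{2.1}$$
Let $V_R^\sharp$ be the subspace where $b_\varphi\in H_0^2(J)$, with the graph norm. It is dense in $V_R$: approximate $Rb_\varphi$ in the trace space $H^{1/2}_{00}(J)$ by mean-zero functions in $C_c^\infty(J)$, and extend the error solenoidally.

**Lemma 2.1.** *Let $R+|R'|\le K$. For $\varphi,\psi\in V_R$,*
$$|b_\varphi|\lesssim d_\varphi,\quad s_\varphi\lesssim Rd_\varphi,\quad |Q_\varphi|\lesssim Rs_\varphi,\quad \|s_\varphi\|_\infty+\|\varphi/R\|\lesssim\|\nabla\varphi\|,\tag{2.2}$$
*and $\Xi_{\psi\varphi}(z)=\int_{\mathbb D_z}\psi_3\,y\cdot\varphi_\perp$ satisfies $\|\Xi_{\psi\varphi}\|_{H^1(J)}\lesssim\|\nabla\psi\|\|\nabla\varphi\|$. For every $g\in H^1(\Omega_R)$,*
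$$\|g\|_6+\|R^{-1/2}g\|_3\lesssim\|\nabla g\|+\|g/R\|.\tag{2.3}$$

**Proof.** The first bound follows from $2\pi Rb_\varphi=\int_{\mathbb D_z}\operatorname{div}_\perp\varphi_\perp$. The second is Poincaré's inequality, since $\varphi$ has mean zero on $\partial\mathbb D_z$. The third is Cauchy–Schwarz. Poincaré's inequality on the rigid end pieces completes the bound on $\varphi/R$. The identity
$$(s_\varphi^2)'=2\int_{\mathbb D_z}\varphi\cdot\partial_z\varphi+2\pi RR'b_\varphi^2$$
bounds $s_\varphi^2$ in $W^{1,1}(J)$. Since $\psi_3$ vanishes on the wall, $|\Xi_{\psi\varphi}'|\lesssim d_\psi s_\varphi+s_\psi d_\varphi+s_\psi s_\varphi/R$, which gives the bound on $\Xi$.

For the $L^6$ bound, cut the tube into pieces whose length is comparable to their radius. Apply the scaled Sobolev inequality on these and on the end pieces, and sum. Finally, $\|R^{-1/2}g\|_3^2\le\|g/R\|\|g\|_6$. ∎

Write $V=V_1$ and $V^\sharp=V_1^\sharp$. The Piola transform
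$$(\mathcal T_R\hat\varphi)(Ry,z)=\Big(\frac{\hat\varphi_\perp}{R}+\frac{R'y\,\hat\varphi_3}{R^2},\ \frac{\hat\varphi_3}{R^2}\Big)(y,z)$$
preserves the flux and is an isomorphism $V\to V_R$. The only delicate term in its gradient is $R''\hat\varphi_3$, which is controlled by $\|R''\|\,\|s_{\hat\varphi}\|_\infty$. A hat always denotes the preimage under $\mathcal T_R$.

On the unit disc $\mathbb D$ let
$$P=\tfrac2\pi(1-|y|^2),\qquad \Pi=\tfrac1{2\pi}(2-|y|^2)y,$$
so that $\int P=1$ and $\operatorname{div}\Pi=P$. For $q\in H^2_0(J)$, the *Poiseuille field*
$$Eq=\mathcal T_R(-q'\Pi,\ qP),$$
extended by zero, belongs to $V_R$ and has flux $q$.

We also need to multiply a field by a function of $z$ while keeping it solenoidal.

**Lemma 2.2.** *Let $R+|R'|\le K$, and let $\chi\in\mathbb R+H_0^2(J)$ be extended as a constant. There is a linear map $\mathcal M_\chi$ on $V_R$ such that $\mathcal M_\chi\varphi$ has flux $\chi Q_\varphi$, equals $\chi\varphi$ for $|z|>L$, and satisfies*
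$$\|\nabla\mathcal M_\chi\varphi-\chi\nabla\varphi\|_{L^2(\mathbb D_z)}\lesssim R|\chi'|d_\varphi+R|\chi''|s_\varphi .$$

**Proof.** Bogovskii's operator $\mathfrak B$ is a bounded right inverse of the divergence, from mean-zero functions in $L^2(\mathbb D)$ to $H^1_0(\mathbb D)^2$; see [Gal94, III.3]. With $g=\varphi_3(R\,\cdot,z)$ and $\bar g=\int_{\mathbb D}g$, define
$$S(Ry,z)=R\,\big(\mathfrak B(g-\bar gP)+\bar g\,\Pi\big)(y).$$
Then $\operatorname{div}_\perp S=\varphi_3$, and $S=Q_\varphi e_r/(2\pi R)$ on the wall. Scaling and differentiation in $z$ give $s_S\lesssim Rs_\varphi$ and $d_S\lesssim s_\varphi+Rd_\varphi\lesssim Rd_\varphi$. Set $\mathcal M_\chi\varphi=\chi\varphi-\chi'(S,0)$. ∎

**Definition 2.3.** A profile has a *$K$-neck of length $\ell\le1/2$ at $z_*$* if $|z_*|\le L/3$, $R(z_*)=\ell^2$, and
$$R(z)-\ell^2\ge(z-z_*)^2/K,\qquad |R''|\le K\quad\text{on }J.$$

For such a profile put $\xi=z-z_*$ and $\omega=\sqrt R$. On $J$ we have $\omega\asymp\ell+|\xi|$ and $|R'|\lesssim\omega$. Hence $\int_J\omega^{-1}\lesssim\log(1/\ell)$, and $\int_J\omega^{-j}\lesssim\ell^{1-j}$ for $j>1$.

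**Lemma 2.4.** *Let $R$ have a $K$-neck and put $[q]=\omega^{-3}|q|+\omega^{-2}|q'|+|q''|$. Then*
$$s_{Eq}\lesssim |q|/R+|q'|,\qquad d_{Eq}\lesssim\omega^{-4}|q|+\omega^{-2}|q'|+|q''|\lesssim [q]/\omega,$$
*and for every $\varphi\in V_R$,*
$$\Big|\int_{\mathbb D_z}\nabla\varphi:\nabla Eq-\frac{8\,Q_\varphi q}{\pi R^4}\Big|\lesssim d_\varphi[q].\tag{2.4}$$

**Proof.** Since $-\Delta P=8/\pi$ and $\varphi_3=0$ on the wall,
$$\int_{\mathbb D_z}\nabla_\perp\varphi_3\cdot\nabla_\perp(Eq)_3=\frac{8\,Q_\varphi q}{\pi R^4}.\tag{2.5}$$
We have $|\nabla_\perp(Eq)_3|\lesssim|q|/R^3$. All other entries of $\nabla Eq$ are bounded by a multiple of
$$\frac{|R'q|}{R^3}+\frac{|q'|+|R''q|}{R^2}+\frac{|q''|}{R}\lesssim\frac{[q]}R .$$
The claims follow because $\mathbb D_z$ has area $\pi R^2$. ∎

To accommodate the volume constraint, fix nonnegative $\zeta_\pm\in C_c^\infty(\{L/2<\pm z<L\})$ of integral one. Set
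$$\mathcal Cg=\zeta_-\int_{-L}^{z_*}g+\zeta_+\int_{z_*}^Lg,\qquad \mathcal Ig(z)=\int_{z_*}^z(g-\mathcal Cg).$$
If $g\in H_0^1(J)$, then $\mathcal Ig\in H_0^2(J)$, and $-2\pi E\mathcal Ig$ has wall velocity $(g-\mathcal Cg)/R$.

Finally, let $R$ be Lipschitz in time with values in $H^2$. Put
$$\lambda=\dot R/R,\qquad X=(\lambda x_\perp,0),\qquad B\varphi=(\lambda\varphi_\perp-\lambda'x_\perp\varphi_3,\ 2\lambda\varphi_3).$$
The time derivative at fixed $(y,z)$ is $g^\circ=\partial_tg+(X\cdot\nabla)g$. Direct differentiation gives
$$(\mathcal T_R\hat\varphi)^\circ=\mathcal T_R\partial_t\hat\varphi-B\mathcal T_R\hat\varphi,\qquad(\nabla g)^\circ=\nabla g^\circ-\nabla g\,\nabla X,\qquad\frac d{dt}\int_{\Omega_R}g=\int_{\Omega_R}(g^\circ+2\lambda g).\tag{2.6}$$

## 3 Koiter energy

Let the wall be a shell of thickness $2\epsilon_0$ with Lamé constants $\lambda_s\ge0$ and $\mu_s>0$. Consider a normal displacement $\eta(z)=R(z)-1$ of the unit cylinder. In the circumferential and axial directions, the linearized changes of metric and curvature are $\operatorname{diag}(\eta,0)$ and $\operatorname{diag}(-\eta,\eta'')$. The Koiter energy of [Len11, Chapter 3] therefore equals $\pi k(\eta,\eta)$, where
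$$k(\eta,b)=\int_J(\alpha\eta''b''+\beta\eta'b'+\gamma\eta b)\,dz .$$
With $\bar\lambda=4\lambda_s\mu_s/(\lambda_s+2\mu_s)$, the coefficients are
$$\alpha=\tfrac13\epsilon_0^3(\bar\lambda+4\mu_s),\qquad\beta=\tfrac23\epsilon_0^3\bar\lambda,\qquad\gamma=(\epsilon_0+\tfrac13\epsilon_0^3)(\bar\lambda+4\mu_s).$$
We use only $\alpha>0$ and $\beta,\gamma\ge0$. After dividing the equations by the surface mass density, we may take that density to be $1$.

## 4 Statement of the problem

The fluid has density $\rho_F>0$ and viscosity $\mu>0$. With $Du$ the symmetric gradient, the system is
$$\begin{aligned}\rho_F(\partial_tu+(u\cdot\nabla)u)&=\operatorname{div}(2\mu Du-p\,\mathrm{id}),\qquad\operatorname{div}u=0\quad\text{in }\Omega_{R(t)},\\ \ddot R+\alpha R''''-\beta R''+\gamma(R-1)&=-\frac R{2\pi}\int_0^{2\pi}e_r\cdot(2\mu Du-p\,\mathrm{id})(e_r-R'e_3)\,d\vartheta .\end{aligned}\tag{4.1}$$
Here $u=\dot Re_r$ on the wall, $u=0$ on the rigid boundary, and the shell is clamped at $z=\pm L$. The wall is rotationally symmetric, but the flow need not be. For a rotationally symmetric flow the angular average is redundant, and (4.1) is the unforced system of [Len11].

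On the wall, incompressibility gives $\partial_ru_r-R'\partial_ru_3=-b_u/R$. Integration by parts yields
$$2\int Du:D\varphi=\int\nabla u:\nabla\varphi-2\pi\int_Jb_ub_\varphi .$$
Put $\rho=\rho_F/2\pi$ and $\sigma=\mu/2\pi$. The variational form of (4.1) is then
$$\rho\int(\partial_tu+(u\cdot\nabla)u)\cdot\varphi+\sigma\int\nabla u:\nabla\varphi+\langle f,b_\varphi\rangle=0\qquad(\varphi\in V_R^\sharp),\tag{4.2}$$
where
$$\langle f,b\rangle=\int_J(\ddot R+\theta\dot R)b+k(R-1,b)$$
and $\theta=-\mu$. The weak formulation in [Len11] corresponds to $\theta=0$. We allow any $\theta\in\mathbb R$, which covers both.

Let $w=\mathcal T_R\partial_t\hat u$. By (2.1) and (2.6),
$$\partial_tu+(u\cdot\nabla)u=w-Bu+((u-X)\cdot\nabla)u,\qquad b_w=\ddot R+\dot R^2/R.\tag{4.3}$$
Introduce the $R$-dependent forms
$$m(\psi,\varphi)=\rho\int\psi\cdot\varphi+\int_Jb_\psi b_\varphi,\qquad a(\psi,\varphi)=\sigma\int\nabla\psi:\nabla\varphi+\theta\int_Jb_\psi b_\varphi,$$
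$$\Gamma(u;\psi,\varphi)=\rho\int\big(((u-X)\cdot\nabla)\psi-B\psi\big)\cdot\varphi-\int_J\lambda b_\psi b_\varphi .$$
In $\Gamma$, the quantities $\lambda,X,B$ are formed with $b_u$ in place of $\dot R$. The term containing $\lambda'$ is read as $-\rho\int_J\lambda(R\,\Xi_{\psi\varphi})'$, so $\Gamma$ is defined for all $u,\psi,\varphi\in V_R$. Equation (4.2) becomes
$$m(w,\varphi)+\Gamma(u;u,\varphi)+a(u,\varphi)+k(R-1,b_\varphi)=0.\tag{4.4}$$
Since $u=X$ on the boundary, the time derivative of $m$ at fixed $\hat\psi,\hat\varphi$ is
$$\dot m(\psi,\varphi)=\Gamma(u;\psi,\varphi)+\Gamma(u;\varphi,\psi),\qquad\Gamma(u;\varphi,\varphi)=\rho\int(\lambda|\varphi|^2-B\varphi\cdot\varphi)-\int_J\lambda b_\varphi^2.\tag{4.5}$$
In particular,
$$\tfrac12\tfrac d{dt}\big(m(u,u)+k(R-1,R-1)\big)+a(u,u)=0.\tag{4.6}$$

Lubrication theory suggests why the tube is special. The force resisting the closure of a parabolic gap of width $\delta$ is proportional to $|\dot\delta|\delta^{-3/2}$ in a planar channel, to $|\dot\delta|\delta^{-1}$ between two surfaces, and to $|\dot\delta|\delta^{-1/2}$ in a tube. Only in the last case can a bounded force close the gap in finite time.

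## 5 Closure

Let $H$ be the completion of $V$ in the norm $(\|\varphi\|^2+\|b_\varphi\|^2)^{1/2}$.

**Definition 5.1.** A profile $R_0$ and a field $u_0\in V^\sharp_{R_0}$ are *admissible data* if (4.4) holds for $(R_0,u_0,w_0)$ with some $\hat w_0\in H$. We write $R_1=b_{u_0}$.

A *strong solution* on $[0,T]$ consists of profiles $R\in W^{1,\infty}(0,T;H^2)$ and a field $u$ with $\hat u\in H^1(0,T;V)\cap W^{1,\infty}(0,T;H)$. They attain the data and satisfy $\dot R=b_u$ and (4.2) for almost every $t$.

A *weak solution* on $[0,T]$ has positive $R\in L^\infty(0,T;H^2)$ with $R(0)=R_0$ and $\dot R=b_u$, and $\hat u\in L^\infty(0,T;H)\cap L^2(0,T;V)$. It satisfies (4.6), integrated from $0$, as an inequality. It also satisfies
$$m(u,\varphi)\big|_0^t=\int_0^t\big(m(u,\mathcal T_R\partial_t\hat\varphi)+\Gamma(u;\varphi,u)-a(u,\varphi)-k(R-1,b_\varphi)\big)$$
for almost every $t$ and all $\hat\varphi\in H^1(0,T;H)\cap L^\infty(0,T;V^\sharp)$, with $u(0)=u_0$.

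Integration by parts shows that every smooth pair with $u_0\in V_{R_0}^\sharp$ is admissible. The following is proved in Appendix A.1.

**Proposition 5.2.** *Admissible data have a strong solution on an interval whose length depends only on upper bounds for $1/\min R_0$, $\|R_0\|_{H^2}$, $\|\hat u_0\|_{V^\sharp}$ and $\|\hat w_0\|_H$. Any weak solution with the same data agrees with a strong solution as long as both exist. Strong solutions satisfy $R\in C([0,T];C^2(\bar J))$, $\dot R\in C([0,T];C^1(\bar J))$ and*
$$\operatorname*{ess\,lim\,sup}_{t\downarrow0}\big(m(w,w)+\alpha\|\dot R''\|^2\big)\le m(w_0,w_0)+\alpha\|R_1''\|^2.\tag{5.1}$$

Fix an even $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. We can now state the main result.

**Theorem 5.3.** *For every $M\ge1$ there is $\ell_M>0$ with the following property. Let $(R_0,u_0)$ be admissible, and let $R_0$ attain its minimum $\ell_0^2\le\ell_M^2$ at a point $z_0$ with $|z_0|\le L/4$. Assume*
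$$\begin{gathered}R_0(z)-\ell_0^2\ge(z-z_0)^2/M\ \text{ on }J,\qquad \ell_0/M\le-R_1(z_0)\le M\ell_0,\\ \|R_0\|_{H^3}+\|R_1\|_{H^2}+\|u_0\|+m(w_0,w_0)^{1/2}\le M.\end{gathered}\tag{5.2}$$
*Then the maximal existence time of the strong solution is*
$$T^*=\frac{2\ell_0^2}{|R_1(z_0)|}\big(1+O(\ell_0^{1/8})\big)<\infty,$$
*and the tube closes at $T^*$ in the following way.*

1. *$R(t)$ converges in $C^2(\bar J)$ to a function $R_*$ with exactly one zero $z_\infty$, and $\kappa_*=\frac12R_*''(z_\infty)>0$.*
2. *The limit*
$$F_*=\lim_{h\to0}\ \alpha\int_JR_*''\ \partial_z^2\Big[\chi\Big(\frac{z-z_\infty}h\Big)\Big]dz$$
*exists and is positive. Thus $R_*'''$ jumps at $z_\infty$ in an averaged sense, and $R_*\notin C^3$.*
3. *As $t\uparrow T^*$,*
$$\min R(t)=\Big(\frac{9F_*}{40\pi\mu}\Big)^2\kappa_*^3\,(T^*-t)^2\big(1+O((T^*-t)^{1/8})\big),\qquad\|\nabla u(t)\|_\infty\gtrsim(T^*-t)^{-2}.$$

The proof is a continuity argument, which we set up first. We have $R_0''(z_0)\ge2/M$, and $R_0''$ is bounded in $C^{1/2}$. Hence there is $\varepsilon=\varepsilon(M)>0$ such that every profile with $\|R-R_0\|_{C^2}\le\varepsilon$ has a critical point $z_*$ near $z_0$, with $|z_*|\le L/3$ and
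$$\frac{R(z)-R(z_*)}{(z-z_*)^2}=\int_0^1(1-s)R''(z_*+s(z-z_*))\,ds\ge\frac1{2M}.$$
Such a profile has a $K$-neck with $K=K(M)$.

As long as the solution stays in this neighbourhood, $z_*(t)$ and $\ell(t)$ are $C^1$ by the implicit function theorem. Moreover,
$$2\ell\dot\ell=\dot R(z_*),\qquad \dot z_*=-\frac{\dot R'(z_*)}{2\kappa},\qquad\kappa:=\tfrac12R''(z_*)\asymp1 .$$

The field $w$ is a poor test function. Its wall velocity contains $\dot R^2/R$, whose $H^2$ norm is of order $\ell^{-3/2}$. We remove this part by setting
$$q_W=-2\pi\mathcal I(\dot R^2),\qquad W=Eq_W,\qquad v=w-W,\qquad e=\mathcal C(\dot R^2)/R,$$
so that $b_v=\ddot R+e$. Our higher energy is
$$N^2=m(v,v)+k(\dot R,\dot R).$$

Until the proof of the theorem, we assume that $\ell_M$ is small and that on some interval $[0,T]$
$$\|R-R_0\|_{C^2}\le\varepsilon,\quad\|\dot R-R_1\|_{C^1}\le1,\quad\frac1{4M}\le-\dot\ell\le M,\quad N\le n:=\ell^{-1/8}.\tag{B}$$
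Estimates are understood for almost every $t$. It follows from (B) that $T\le4M\ell_0$ and
$$|\dot R|\lesssim\omega,\quad|\dot R'|+|\dot z_*|\lesssim1,\quad|\lambda|+|B|+|\nabla X|\lesssim\omega^{-1},\quad|\lambda'|\lesssim\omega^{-2},\quad R|\lambda''|\lesssim\omega^{-1}+|\dot R''|.\tag{5.3}$$
Also $|q_W^{(j)}|\lesssim\omega^{3-j}$ for $j\le2$. Lemma 2.4 therefore gives
$$\|W\|+\|b_W\|+\|e\|_{H^2}\lesssim1,\qquad\|\nabla W\|\lesssim\ell^{-1/2}.\tag{5.4}$$

**Lemma 5.4.** *We have*
$$\|w\|+\|\ddot R\|+\|\dot R\|_{H^2}+\|\nabla u\|^2+|\langle f,\zeta_\pm/R\rangle|\lesssim n,$$
*and for every $\varphi\in V_R^\sharp$,*
$$\Big|\sigma\int\nabla u:\nabla\varphi+\langle f,b_\varphi\rangle\Big|\lesssim n\|\omega\nabla\varphi\|.\tag{5.5}$$

**Proof.** All bounds in the first line, except that on $\nabla u$, follow from (B) and (5.4). By (4.6), $\|u\|\lesssim1$. Testing (4.4) with $u$ and using (4.5) gives
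$$\|\nabla u\|^2\lesssim n+\|u\|\|u/\omega\|\lesssim n+\|\nabla u\|.$$
Hence $\|\nabla u\|^2\lesssim n$. In (4.3) we now have $\|w-Bu\|+\|((u-X)\cdot\nabla)u\|_{3/2}\lesssim n$. By (2.2), and by (2.3) with $g=\omega\varphi$, we have $\|\varphi\|+\|\varphi\|_3\lesssim\|\omega\nabla\varphi\|$. This proves (5.5). ∎

Next we show that the flow in the neck is close to a Poiseuille flow, and that little fluid passes through it.

**Lemma 5.5.** *With $Q=Q_u$ and $\tilde u=u-EQ$,*
$$|Q|\lesssim\omega^4,\qquad\|\nabla\tilde u/\omega\|\lesssim n,\qquad\|\nabla u/\omega\|\lesssim\ell^{-1/2}.$$

**Proof.** Put $Q_*=Q(z_*)$ and $Y=\|\nabla\tilde u/\omega\|$. From $Q'=-2\pi R\dot R$ we get
$$|Q-Q_*|\lesssim\omega^4,\quad|Q'|\lesssim\omega^3,\quad|Q''|\lesssim\omega^2,\quad[Q]\lesssim\omega+|Q_*|\omega^{-3}.$$
Since $|Q|\lesssim R^2d_u$, Lemma 2.4 also gives $\|\nabla\tilde u\|\lesssim n$.

Test (5.5) with $\varphi=\mathcal M_{1/R}\tilde u$. This field has zero flux, hence zero wall velocity. By Lemma 2.2, $\nabla\varphi-\nabla\tilde u/R$ has cross-sectional norm $O(d_{\tilde u}/\omega)$. Therefore
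$$\|\omega\nabla\varphi\|\lesssim Y,\qquad\int\nabla\tilde u:\nabla\varphi\ge Y^2-CnY .$$
The leading term in (2.4) vanishes, so $|\int\nabla EQ:\nabla\varphi|\lesssim Y\|[Q]/\omega\|$. We obtain
$$Y\lesssim n+|Q_*|\ell^{-7/2}.\tag{5.6}$$

Now test with $E\zeta_0$, where $\zeta_0=\int_{-L}^z(\zeta_--\zeta_+)$. This function is nonnegative, equals $1$ for $|z|\le L/2$, and satisfies $[\zeta_0]\lesssim\omega^{-3}$. Using (2.4) and $d_u\lesssim|Q_*|\omega^{-4}+1+d_{\tilde u}$, we find
$$\Big|\int_J\frac{Q\zeta_0}{R^4}\Big|\lesssim n\ell^{-5/2}+|Q_*|\ell^{-6}+\ell^{-2}+Y\ell^{-3/2}.$$
The left side is at least $c|Q_*|\ell^{-7}-C\ell^{-3}$. Together with (5.6), this gives $|Q_*|\lesssim\ell^4$ for small $\ell$. Hence $|Q|\lesssim\omega^4$, $Y\lesssim n$ and $d_{EQ}\lesssim1$, and the last claim follows. ∎

We can now compute the force on the neck. Set $\chi_h=\chi(\xi/h)$ and
$$F_h(t)=\alpha\int_JR''\chi_h'',\qquad F(t)=-\frac{40\pi\mu}9\,\kappa^{-3/2}\dot\ell .$$

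**Proposition 5.6.** *For every $t\in[0,T]$ we have $\|R\|_{H^3}\lesssim n$, and*
$$|F_h-F|\lesssim\ell^{1/8}\qquad\text{whenever }\sqrt\ell\le h\le2\sqrt\ell.\tag{5.7}$$

**Proof.** By continuity it suffices to treat almost every $t$. For $b\in H_0^2(J)$ let $q=-2\pi\mathcal I(Rb)$. Testing (5.5) with $Eq$ and using Lemmas 2.4 and 5.4 gives
$$\langle f,b\rangle=-\frac{8\sigma}\pi\int_J\frac{Qq}{R^4}+O\big(n\|[q]\|+n\|Rb\|_1\big).\tag{5.8}$$
In general $|q|\lesssim\omega^3\|b\|_\infty$ and $[q]\lesssim\|b\|_\infty+|b'|$. Since $|Q|\lesssim\omega^4$ and $\log(1/\ell)\lesssim n$, it follows that $|\langle f,b\rangle|\lesssim n\|b\|_{H^1}$. Thus $\|R''''\|_{H^{-1}}\lesssim n$, which proves the first claim.

Now take $b=\chi_h$. Then
$$|q|\lesssim\min(\omega,h)^3,\qquad[q]\lesssim\min(1,h/\omega)^3.$$
The error in (5.8) is therefore $O(nh^{1/2})$. So is
$$\langle f,\chi_h\rangle-F_h=\int_J\big(\ddot R+\theta\dot R-\beta R''+\gamma(R-1)\big)\chi_h .$$
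The region $|\xi|>L/6$ contributes $O(h^3)$ to the integral in (5.8).

On $|\xi|\le L/6$ the functions $\zeta_\pm$ vanish. There put
$$\bar R=\ell^2+\kappa\xi^2,\qquad G=\ell^2\xi+\tfrac13\kappa\xi^3,\qquad G_h=\int_0^\xi\bar R\chi_h .$$
The bounds on $\|R\|_{H^3}$ and $\|\dot R\|_{H^2}$ give
$$R=\bar R+O(n|\xi|^{5/2}),\qquad\dot R=2\ell\dot\ell+\dot R'(z_*)\xi+O(n|\xi|^{3/2}).$$
As $R\asymp\bar R$, we deduce
$$\begin{gathered}R^{-4}=\bar R^{-4}+O(n\omega^{-15/2}),\qquad Q=Q_{\rm ev}-4\pi\ell\dot\ell\,G+O(n\omega^{9/2}),\\ q=-2\pi G_h+O\big(n\omega^{1/2}\min(\omega,h)^3\big).\end{gathered}$$
Here $Q_{\rm ev}=Q(z_*)-2\pi\dot R'(z_*)\int_0^\xi s\bar R(s)\,ds$ is even in $\xi$ and is $O(\omega^4)$.

Replace the three factors in $Qq/R^4$ one at a time. The total error is at most a multiple of
$$n\int_J\omega^{-7/2}\min(\omega,h)^3\lesssim nh^{1/2}.$$
The term with $Q_{\rm ev}$ integrates to zero, because $G_h$ is odd. What remains is $8\pi^2\ell\dot\ell\int GG_h\bar R^{-4}$. Replacing $G_h$ by $G$ and the interval by $\mathbb R$ costs $O(\ell/h)$. Finally,
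$$\int_{\mathbb R}\frac{G^2}{\bar R^4}=\frac1{\ell\kappa^{3/2}}\int_{\mathbb R}\frac{(s+s^3/3)^2}{(1+s^2)^4}\,ds=\frac{5\pi}{36\,\ell\kappa^{3/2}}.$$
Since $\frac{8\sigma}\pi\cdot8\pi^2\cdot\frac{5\pi}{36}=\frac{40\pi\mu}9$ and $nh^{1/2}\asymp\ell^{1/8}$, this is (5.7). ∎

The last ingredient controls the acceleration. It is essential that no power of $n$ multiplies $1/\ell$ on the right.

**Proposition 5.7.** *$N^2$ is absolutely continuous, and $\frac d{dt}N^2\le C/\ell$.*

**Proof.** Fix $\hat\varphi\in V^\sharp$ and put $\varphi=\mathcal T_R\hat\varphi$, $b=b_\varphi$. Then $\varphi^\circ=-B\varphi$ and $\dot b=-\lambda b$. With
$$U=W-Bu+((u-X)\cdot\nabla)u,\qquad Z_1(\varphi)=\int\nabla u:\nabla\varphi,\qquad Z_2(\varphi)=\int U\cdot\varphi,$$
equation (4.2) reads
$$m(v,\varphi)+k(R-1,b)+\sigma Z_1(\varphi)+\rho Z_2(\varphi)+\int_J(\theta\dot R-e)b=0 .$$
Differentiate in time, and use $k(R-1,\lambda b)=\langle f,\lambda b\rangle-\int(\ddot R+\theta\dot R)\lambda b$. This gives
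$$\frac d{dt}m(v,\varphi)+k(\dot R,b)=-\sigma\dot Z_1(\varphi)-\rho\dot Z_2(\varphi)+\langle f,\lambda b\rangle-\int_J(\lambda b_v+\theta\ddot R-\dot e)b .$$
The computations below show that the right side extends to an element of $L^2(0,T;V')$. Lemma A.1 therefore allows the choice $\varphi=v$. By (4.5), the singular terms $\int\lambda b_v^2$ cancel, and we get
$$\frac12\frac d{dt}N^2=-\sigma\dot Z_1(v)-\rho\dot Z_2(v)+\langle f,\lambda b_v\rangle-\rho\int(\lambda|v|^2-Bv\cdot v)-\int_J(\theta\ddot R-\dot e)b_v-k(\dot R,e).\tag{5.9}$$
From the definitions, $\|\dot e\|+\|\dot q_W\|_{H^1}\lesssim n$. The last three terms of (5.9) are therefore $O(n\|\nabla v\|+n^2)$. We estimate the other three, using $n^4=\ell^{-1/2}$.

*The viscous term.* By (5.3) and (2.2), every $\varphi\in V_R$ satisfies
$$d_{B\varphi}+s_{B\varphi}/R\lesssim d_\varphi/\omega+|\dot R''|\,\|\nabla\varphi\|.$$
Hence $u^\circ-v=W-Bu$ obeys
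$$\|\nabla(W-Bu)\|+\|(W-Bu)/R\|\lesssim\ell^{-1/2},\tag{5.10}$$
by (5.4) and Lemma 5.5. By (2.6),
$$\dot Z_1(\varphi)=\int\nabla u^\circ:\nabla\varphi-\int\nabla u:\nabla(B\varphi)+O\Big(\int_Jd_ud_\varphi/\omega\Big).$$
Placing the weight $1/\omega$ on $\nabla u$ gives
$$\dot Z_1(\varphi)=\int\nabla v:\nabla\varphi+O(\ell^{-1/2}\|\nabla\varphi\|).\tag{5.11}$$

*The force term.* For $\varphi\in V_R^\sharp$ put
$$q=\mathcal I(\lambda'Q_\varphi),\qquad\Phi=\mathcal M_\lambda\varphi-Eq .$$
By (2.1), $b_\Phi=\lambda b_\varphi-\mathcal C(\lambda'Q_\varphi)/(2\pi R)$. Let $\bar d(z)$ be the mean of $d_\varphi$ between $z_*$ and $z$. Hardy's inequality gives $\|\bar d\|\le2\|d_\varphi\|$. By (5.3) and (2.2),
$$|\lambda'Q_\varphi|\lesssim\omega^2d_\varphi,\qquad\Big|\int_{z_*}^z\lambda'Q_\varphi\Big|\lesssim\omega^3\bar d,\qquad|(\lambda'Q_\varphi)'|\lesssim d_\varphi+|\dot R''|s_\varphi .$$
Lemmas 2.2 and 2.4 now yield
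$$d_\Phi\lesssim(d_\varphi+\bar d)/\omega+(1+|\dot R''|)\|\nabla\varphi\|,$$
and $\Phi=0$ for $|z|>L$. Apply (5.5) to $\Phi$ and use Lemmas 5.4 and 5.5:
$$|\langle f,\lambda b_\varphi\rangle|\lesssim(\|\nabla u/\omega\|+n^2)\|\nabla\varphi\|\lesssim\ell^{-1/2}\|\nabla\varphi\|.\tag{5.12}$$

*The inertial term.* By (2.6), $\dot Z_2(v)=\int U^\circ\cdot v+\int U\cdot(2\lambda v-Bv)$, where
$$U^\circ=E\dot q_W-BW-B^\circ u-Bu^\circ+((u^\circ-X^\circ)\cdot\nabla)u+((u-X)\cdot\nabla)u^\circ-\nabla u\,\nabla X\,(u-X).$$
Put $Y=\|\nabla v\|+\ell^{-1/2}$. We have $\|u^\circ\|\lesssim n$, and (5.10) gives $\|\nabla u^\circ\|+\|u^\circ\|_6\lesssim Y$. There are four groups of terms.

- The fields $E\dot q_W$, $BW$, $Bu^\circ$ and $\omega^{-1}(W-Bu)$, multiplied by $R$, are $O(n)$ in $L^2$. Paired with $v/R$, they contribute $O(nY)$.
- The term with $\nabla X$ and the convective part of $U\cdot(2\lambda v-Bv)$ are bounded by a multiple of $\|\nabla u\|\|u-X\|_6\|v/\omega\|_3\lesssim nY$.
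- We have $X^\circ=(\ddot Ry,0)$. Also $\dot\lambda=\ddot R/R-\lambda^2$ and $\lambda'x_\perp=(\dot R'-\lambda R')y$, so
$$B^\circ u=-(\ddot R'y\,u_3,0)+O\big((1+|\ddot R|)|u|/R\big).$$
The term with $\ddot R'$ is understood after integration by parts, as in the definition of $\Gamma$. Its contribution has absolute value $|\int_J\ddot R\,\Xi_{uv}'|$. By Lemma 2.1, the terms with $X^\circ$ and $B^\circ$ together are bounded by a multiple of $(1+\|\ddot R\|)\|\nabla u\|\|\nabla v\|\lesssim n^2Y$.
- The two convective terms containing $u^\circ$ are $O(nY\|v\|_3)=O(n^{3/2}Y^{3/2})$.

Inserting these bounds, (5.11) and (5.12) into (5.9), we arrive at
$$\tfrac12\tfrac d{dt}N^2+\sigma\|\nabla v\|^2\le C\big(\ell^{-1/2}Y+n^{3/2}Y^{3/2}\big).$$
Young's inequality and $n^6\le1/\ell$ finish the proof. ∎

The identity (5.9) does not need the bound $N\le n$. Without that bound, the same computations hold with constants depending on the solution. So $N$ has a continuous representative on any compact interval on which the other bounds in (B) hold.

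**Proof of Theorem 5.3.** By continuity, the first three conditions in (B) hold for a short time. By (5.1) and (5.4), $N(0)\lesssim1$. Hence all of (B) holds initially if $\ell_M$ is small. We show that (B) on $[0,T]$ implies strictly better bounds there.

Since $-\dot\ell\asymp1$, Proposition 5.7 gives
$$N^2\lesssim1+\log(\ell_0/\ell).$$
Thus $N\le n/2$ for small $\ell_M$.

Next let $s<t$ with $\ell(s)\le4\ell(t)$, so that $t-s\lesssim\ell(s)$. Interpolation, Lemma 5.4 and Proposition 5.6 give
$$\|R(t)-R(s)\|_{C^2}\lesssim n(t-s)^{1/2},\qquad\|\dot R(t)-\dot R(s)\|_{C^1}\lesssim n(t-s)^{1/4}.$$
For fixed $h$,
$$|\dot F_h|=\alpha\Big|\int_J(\dot R''+\dot z_*R''')\chi_h''\Big|\lesssim nh^{-3/2}.\tag{5.13}$$
The value $h=\ell(s)^{1/2}$ is allowed in (5.7) at both times. Hence $|F(t)-F(s)|\lesssim\ell(s)^{1/8}$. Summing over successive intervals on which $\ell$ drops by a factor $4$, we obtain for all $0\le s<t\le T$
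$$\|R(t)-R(s)\|_{C^2}+\|\dot R(t)-\dot R(s)\|_{C^1}+|F(t)-F(s)|\lesssim\ell(s)^{1/8}.\tag{5.14}$$
The curvature $\kappa$ satisfies the same estimate, because $|z_*(t)-z_*(s)|\lesssim\ell(s)$ and $\|R''(s)\|_{C^{1/2}}\lesssim\ell(s)^{-1/8}$. By the definition of $F$, it follows that
$$|\dot\ell(t)-\dot\ell(s)|\lesssim\ell(s)^{1/8}.\tag{5.15}$$
Now take $s=0$. Since $1/(2M)\le-\dot\ell(0)\le M/2$, all remaining bounds in (B) improve.

Consequently (B) holds on the maximal interval $[0,T^*)$, and $T^*\le4M\ell_0$. If $\ell$ had a positive limit, the solution at almost every time would be an admissible datum with uniformly bounded norms. Proposition 5.2 would then continue it beyond $T^*$. Hence $\ell\to0$, and (5.15) gives the formula for $T^*$.

By (5.14), $R(t)$ converges in $C^2$. The neck inequality passes to the limit, which proves assertion 1. Also, $F(t)$ converges to a positive number. Take $h=\ell(s)^{1/2}$ and integrate (5.13) over $(s,T^*)$. This gives $F_h(T^*)=F(s)+O(\ell(s)^{1/8})$, so that number is $F_*$. If $R_*$ were $C^3$, one integration by parts would give $F_*=0$. This proves assertion 2.

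By (5.15),
$$-\dot\ell=\frac{9F_*\kappa_*^{3/2}}{40\pi\mu}+O(\ell^{1/8}).$$
Integration gives the law for $\min R=\ell^2$. Finally, $\dot R\le-c\ell$ on $[z_*,z_*+c\ell]$ for a small constant $c>0$. By (2.1), $|Q|\gtrsim\ell^4$ on part of this interval. Since $|Q|\lesssim R^3\|\nabla u\|_\infty$, we get $\|\nabla u\|_\infty\gtrsim\ell^{-2}$. ∎

## 6 Smooth initial data

The bound on $w_0$ in (5.2) requires the bending force and the viscous force to balance to leading order in the neck. We now arrange this. Admissible data are given the topology of $(R_0,\hat u_0,\hat w_0)\in H^3\times V^\sharp\times H$.

**Theorem 6.1.** *There is $M$ such that, for every small $\ell_0$, some rotationally symmetric $C^\infty$ data satisfy (5.2). The conclusions of Theorem 5.3 hold for all admissible data in a neighbourhood of them, with no symmetry assumption on the fluid.*

**Proof.** Write $\ell=\ell_0$, $\bar R=\ell^2+z^2$ and $G=\ell^2z+z^3/3$. In this proof $\omega=\ell+|z|$. The model pressure
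$$\bar p(z)=32\mu\ell\int_z^\infty G\bar R^{-4}$$
is smooth and even, with $0<\bar p\lesssim\ell\omega^{-4}$. Let $\Sigma$ solve
$$\alpha\Sigma''''=\bar R\bar p,\qquad\Sigma(0)=\Sigma'(0)=\Sigma''(0)=\Sigma'''(0)=0 .$$
Then $\Sigma$ is even, $|\Sigma'''|\lesssim1$ and $0\le\Sigma\lesssim|z|^3$.

Choose $z_1<L/2$, independent of small $\ell$, such that $\bar R+\Sigma\le1$ for $|z|\le2z_1$. With $\zeta=\chi(z/z_1)$, set
$$R_0=\zeta(\bar R+\Sigma)+1-\zeta,\qquad Q=4\pi\ell\,\zeta\int_0^zR_0,\qquad u_0=EQ .$$
Then $\ell^2+cz^2\le R_0\le1$, $R_0(0)=\ell^2$ and $\|R_0\|_{C^3}\lesssim1$. Moreover $R_1=-2\ell$ for $|z|\le z_1$, and $\|R_1\|_{H^2}\lesssim\ell$. For $j\le3$ we have $|Q^{(j)}|\lesssim\ell\omega^{3-j}$ and $|R_0^{(j)}|\lesssim\omega^{2-j}$. Therefore
$$|u_{0,\perp}|+|X|\lesssim\ell,\qquad|\nabla_\perp u_0|\lesssim\ell\omega^{-3},\qquad|\partial_z^ju_0|\lesssim\ell\omega^{-1-j}\quad(j\le2).\tag{6.1}$$

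It remains to bound the last three terms of (4.4) by a multiple of $\|\varphi\|+\|b_\varphi\|$. Cross-sections have area comparable to $\omega^4$, so (6.1) gives this bound for $\Gamma(u_0;u_0,\varphi)$. The term with $\theta$ is immediate.

For the viscous term, let $p$ be the even solution of $p'=-8\mu Q/(\pi R_0^4)$ with $p(\pm L)=0$. By (2.5) and (2.1),
$$\sigma\int\nabla_\perp u_{0,3}\cdot\nabla_\perp\varphi_3=-\int_JpR_0\,b_\varphi .$$
For $|z|\le z_1$ we have $R_0=\bar R(1+O(\omega))$ and $Q=4\pi\ell G(1+O(\omega))$. Hence $p'-\bar p'=O(\ell\omega^{-4})$ and $p-\bar p=O(\ell\omega^{-3})$. It follows that
$$\alpha R_0''''-pR_0=\bar R\bar p-pR_0=O(\ell/\omega).$$
For $|z|\ge z_1$ both terms on the left are bounded. This controls the sum of $k(R_0-1,b_\varphi)$ and the leading viscous term.

The matrix $\nabla_\perp u_{0,\perp}$ is symmetric. Integration by parts on the disc and incompressibility give
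$$\int_{\mathbb D_z}\nabla_\perp u_{0,\perp}:\nabla_\perp\varphi_\perp=\int_{\mathbb D_z}\partial_zu_{0,3}\,\partial_z\varphi_3-2\pi R_1b_\varphi .$$
All remaining derivatives of $\varphi$ are thus $z$-derivatives, and we integrate them by parts. By (6.1), $\|\partial_z^2u_0\|^2\lesssim\ell^2\int_J\omega^{-2}\lesssim1$. The coefficient of $b_\varphi$ in the wall term is bounded by a multiple of $|\partial_zu_0|R_0|R_0'|\lesssim1$. This proves $m(w_0,w_0)\lesssim1$.

The minimum of $R_0$ is nondegenerate, so (5.2) holds in a neighbourhood of these data with $2M$ in place of $M$. It suffices to take $\ell_0<\ell_{2M}$. ∎

**Corollary 6.2.** *Suppose the maximal tubular neighbourhood of $\partial\Omega$ has radius $1$, as for a tube that widens gently into two large rigid chambers. Then the unforced system of [Len11] has a solution with smooth data and a finite maximal existence time, at which the shell touches itself.*

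**Proof.** Take the data of Theorem 6.1. By uniqueness, the solution is rotationally symmetric. Averaging test functions over rotations shows that the equations also hold for test displacements that depend on the angle. Thus $(R-1,u)$ is a weak solution in the sense of [Len11, Chapter 5] on every $(0,T)$ with $T<T^*$. By (5.14), $\|R(t)-1\|_\infty<1$ there, and this norm tends to $1$. At $T^*$ the whole circle $z=z_\infty$ of the shell meets in one point. ∎

By Proposition 5.2, no weak solution in the sense of Definition 5.1 avoids this contact.

## 7 Outlook

Closure lies far outside the range of small strains for which the linear Koiter energy is derived. Theorem 5.3 shows that viscosity does not keep solutions away from it. A global theory for this tube model must therefore allow changes of topology.

Three questions are not settled here. The first is whether an initially undeformed tube can close without forcing. The second is how a closing neck reacts to perturbations of the wall that break the rotational symmetry. The third concerns an unforced flat plate in three dimensions, where the resistance $\delta^{-1}$ just fails to be integrable and the present mechanism does not apply.

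## Appendix

Here fields are pulled back to $\Omega$ by $\mathcal T_R^{-1}$, and hats are dropped. Constants may depend on upper bounds for $\|R\|_{H^2}$ and $1/\min R$.

### A.1 Proof of Proposition 5.2

Put $A=R^2$, $\tau\varphi=-Q_\varphi'/\pi$ and $\mathcal K(A)=\frac12k(R-1,R-1)$. The system becomes
$$\dot A=\tau u,\qquad\mathfrak r:=m(\dot u,\cdot)+\Gamma(u;u,\cdot)+a(u,\cdot)+D\mathcal K(A)[\tau\,\cdot]=0\quad\text{on }V^\sharp .$$
Since $H^2(J)$ is an algebra, Lemma 2.1 shows that $\mathcal K,m,a,\Gamma$ depend smoothly on positive $A\in1+H^2_0$. The form $m$ is bounded and coercive on $H$. The form $a$ is bounded on $V$ and satisfies $a(\varphi,\varphi)\ge c\|\varphi\|_V^2-C\|\varphi\|_H^2$. Lemma 2.1 and the trace bound $\|b_\varphi\|_4\lesssim\|\varphi\|_V$ give
$$|\Gamma(u;\psi,\varphi)|\lesssim\|u\|_H^{1/2}\|u\|_V^{1/2}\|\psi\|_V\|\varphi\|_V.\tag{A.1}$$
The same upper bounds hold for the derivatives of the forms in $A$.

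*Stability.* We use a relative energy, as in [SSr22]. Let $(A_i,u_i)$, $i=1,2$, have the regularity of strong solutions, the same initial values, $\dot A_i=\tau u_i$, and residuals $\mathfrak r_i$. Put $\psi=u_1-u_2$, $\tilde A=A_1-A_2$, $\tilde R=R_1-R_2$ and
$$\mathcal R=\tfrac12m_1(\psi,\psi)+\mathcal K(A_1)-\mathcal K(A_2)-D\mathcal K(A_2)[\tilde A].$$
The elastic part equals $\frac12k(\tilde R,\tilde R)-\frac12k(R_2-1,\tilde R^2/R_2)$. Its second term is $O(\|\tilde R\|_{C^1}\|\tilde R\|_{H^2})$. By interpolation, for large $C_1$,
$$\mathcal R+C_1\|\tilde A\|^2\asymp\|\psi\|_H^2+\|\tilde A\|_{H^2}^2 .$$
Using (4.5), we compute
$$\begin{aligned}\dot{\mathcal R}+a_1(\psi,\psi)={}&(\mathfrak r_1-\mathfrak r_2)(\psi)+(m_2-m_1)(\dot u_2,\psi)+(a_2-a_1)(u_2,\psi)+(\Gamma_2-\Gamma_1)(u_2;u_2,\psi)\\&-\Gamma_1(\psi;u_2,\psi)+\big(D\mathcal K(A_1)-D\mathcal K(A_2)-D^2\mathcal K(A_2)\tilde A\big)[\dot A_2].\end{aligned}\tag{A.2}$$
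By (A.1), the terms on the right after the first are at most
$$\tfrac c2\|\psi\|_V^2+C(\|\psi\|_H^2+\|\tilde A\|_{H^2}^2).$$
Here $C$ involves strong norms of the second pair only.

*Uniqueness.* Let the first pair be a weak solution and the second a strong solution. Then (A.2) holds in integrated form as an inequality, without the residual term. Indeed, the energy inequality replaces $\mathfrak r_1(u_1)=0$, and the weak formulation with test function $u_2$ replaces $\mathfrak r_1(u_2)=0$. For $\mathfrak r_2(u_1)=0$, mollify $u_1$ in time and integrate the elastic term by parts in time before passing to the limit. The rule (4.5) for $m_1(u_2,u_2)$ follows by mollifying $R_1$ in time, since $\dot m$ is continuous in $\dot R\in L^2$ on $V\times V$. Gronwall's lemma gives $\psi=0$ and $\tilde A=0$.

*Existence.* Choose increasing finite-dimensional subspaces of $V^\sharp$ that contain $u_0$ and have dense union. Let $(A_j,u_j)$ be the Galerkin solutions with initial value $(R_0^2,u_0)$. Then $w_j=\dot u_j$ starts at the $m$-orthogonal projection of $w_0$. Differentiate the equation and test with $w_j$. Omitting $j$, and writing $\mathcal E=m(w,w)+D^2\mathcal K[\dot A,\dot A]$, we get
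$$\tfrac12\dot{\mathcal E}+a(w,w)=\tfrac12D^3\mathcal K[\dot A,\dot A,\dot A]-\dot m(w,w)-\Gamma(w;u,w)-\dot\Gamma(u;u,w)-\dot a(u,w).$$
Here $D^2\mathcal K[\dot A,\dot A]=k(\dot R,\dot R)-k(R-1,\dot R^2/R)$. As above, for large $C_1$,
$$\mathcal E_1:=\mathcal E+C_1\|u\|_V^2\asymp\|w\|_H^2+\|u\|_{V^\sharp}^2 .$$
By (A.1) and Young's inequality,
$$\dot{\mathcal E}_1+c\|w\|_V^2\le C(1+\mathcal E_1)^3,$$
and the same upper bound holds for $\dot{\mathcal E}$. This gives uniform bounds on an interval of the asserted length, with $\mathcal E(t)\le\mathcal E(0)+Ct$.

Let $(A,u)$ be a weak limit and $\mathfrak r$ its residual. The Galerkin residuals $\mathfrak r_j$ are bounded in $L^\infty(0,T;(V^\sharp)')$. If $P_j$ is the $V^\sharp$-orthogonal projection, then
$$\mathfrak r_j(u_j-u)=\mathfrak r_j(P_ju-u)\to0\quad\text{in }L^1(0,T).$$
Also $\int_0^t\mathfrak r(u_j-u)\to0$ by weak convergence. So (A.2) and Gronwall's lemma give $A_j(t)\to A(t)$ in $H^2$ and $u_j\to u$ in $L^2(0,T;V)$. Therefore $\mathfrak r=0$.

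The difference $\mathcal E-m(w,w)-\alpha\|\dot R''\|^2$ is continuous under strong $H^2$ convergence of $R$ and weak $H^2$ convergence of $\dot R$. Hence $\mathcal E(t)\le\mathcal E(0)+Ct$ and lower semicontinuity yield (5.1).

Finally, test (4.2) with $E\mathcal I(Rb)$, taking $z_*=0$ in the definition of $\mathcal I$. This bounds $f$ in $L^\infty(0,T;H^{-1})$, so $R\in L^\infty(0,T;H^3)$. The continuity statements follow by interpolation. ∎

### A.2 An energy identity

**Lemma A.1.** *Let $(R,u)$ be a strong solution. Let $v\in L^\infty(0,T;H)\cap L^2(0,T;V)$ satisfy $\tau v=2R(\ddot R+e)$, with $e\in L^\infty(0,T;H_0^2)$. Suppose that $\mathcal G\in L^2(0,T;V')$ and*
$$\frac d{dt}m(v,\varphi)+k\Big(\dot R,\frac{\tau\varphi}{2R}\Big)=\mathcal G(\varphi)\qquad(\varphi\in V^\sharp)$$
*in distributions. Then*
$$\frac12\frac d{dt}\big(m(v,v)+k(\dot R,\dot R)\big)=\mathcal G(v)-\Gamma(u;v,v)-k(\dot R,e).$$

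**Proof.** Let a subscript $\epsilon$ denote mollification in time with an even kernel. We use Friedrichs' commutator lemma: for a Lipschitz family $\Lambda(t)$ of bounded operators between separable Hilbert spaces, the maps $g\mapsto\partial_t((\Lambda g)_\epsilon-\Lambda g_\epsilon)$ are uniformly bounded on $L^2$ and tend to zero strongly, locally in time.

Since $\frac12\tau v=\partial_t(R\dot R)-\dot R^2+Re$, we have $v_\epsilon(t)\in V^\sharp$. Mollify the equation and test it with $\phi v_\epsilon$, where $\phi\in C_c^\infty(0,T)$. Apply the commutator lemma to the operator defined by $m$ on $H$. The first term then converges to
$$-\tfrac12\int\dot\phi\,m(v,v)+\tfrac12\int\phi\,\dot m(v,v).$$
The elastic term is
$$\int k\Big(\dot R,\ R^{-1}\big(\phi\,(R(\ddot R+e))_\epsilon\big)_\epsilon\Big).$$
Apply the commutator lemma twice to multiplication by $R$ on $H_0^2$. This term becomes
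$$\int\phi\,k(\dot R_\epsilon,\partial_t\dot R_\epsilon)+\int\phi\,k(\dot R,e)+o(1),$$
and its first summand converges to $-\frac12\int\dot\phi\,k(\dot R,\dot R)$. The right side of the equation converges to $\int\phi\,\mathcal G(v)$. Since $\dot m(v,v)=2\Gamma(u;v,v)$, the identity follows. ∎
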